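# Finite groups of rank r act freely on products of O(r log r) spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ünlü and Yalçın proved that a finite group with a faithful representation of fixity $f$ acts freely and homologically trivially on a finite complex homotopy equivalent to a product of $f+1$ spheres. The least possible fixity is not bounded in terms of the rank of the group. We prove that $O(r\log 2r)$ spheres suffice for every finite group of rank $r$, and that $O(r)$ suffice for simple groups. This gives the existence half of the Benson–Carlson rank conjecture up to a logarithmic factor. We also strengthen the fixity theorem to a statement that can be checked one prime at a time.

## 1. Introduction

For a finite group $G$, let $\operatorname{rk}_p(G)$ be the largest rank of an elementary abelian $p$-subgroup, and put $\operatorname{rk}(G)=\max_p\operatorname{rk}_p(G)$. Let $h(G)$ be the least $t\ge1$ such that $G$ acts freely, cellularly and trivially on integral homology on a finite CW complex homotopy equivalent to a product of $t$ spheres of odd dimensions at least $3$. Throughout, $\log=\log_2$, and all constants implied by $O(\cdot)$ are absolute.

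The rank conjecture of Benson and Carlson [BC] predicts that $G$ acts freely on a finite complex homotopy equivalent to a product of $\operatorname{rk}(G)$ spheres, and that fewer spheres never suffice.

### Previous results

The *fixity* of a complex representation $V$ is $\max_{g\ne1}\dim V^g$. The best general upper bound known to me is that of Ünlü and Yalçın [UY], which builds on [ADU]. If $G$ has a faithful representation of fixity $f$, then
$$h(G)\le f+1. \tag{1}$$
Davis [D] showed that, at the cost of one more sphere, such an action can be replaced by a smooth action on an actual product of spheres.

Free actions with the conjectured number of spheres have been constructed for several classes, including:

- groups of rank one (Swan [S2]);
- $p$-groups of rank two (Adem–Smith [AS]);
- groups of rank two that do not involve $\mathrm{Qd}(p)=(\mathbb Z/p)^2\rtimes SL_2(p)$ for odd $p$ (Jackson [J]);
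- $p$-groups of rank three with $p$ odd, and $p$-groups of class two (Klaus [K], who notes overlapping work of Jackson and of Ünlü–Yalçın).

The conjecture is open already for $\mathrm{Qd}(p)$; see the recent survey [HY2]. I know of no earlier bound on the number of spheres in terms of the rank alone, even for $p$-groups.

### New results

**Theorem A.** *There is an absolute constant $C$ such that every finite group $G$ of rank $r\ge1$ satisfies*
$$h(G)\le C\,r\log(2r).$$
*If $G$ is nonabelian simple, then $h(G)\le Cr$. If $G$ is a $p$-group, then $h(G)\le r(\lceil\log r\rceil+1)$ for odd $p$, and $h(G)\le r(\lceil\log r\rceil+2)$ for $p=2$.*

Davis's theorem [D, Theorem 1] says the following. If $G$ acts freely and homologically trivially on a finite complex homotopy equivalent to a product $P$ of simply connected spheres, then $G$ acts smoothly, freely and homologically trivially on $P\times S^n$ for all $n\ge\dim P$. We therefore obtain:

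**Corollary B.** *Every finite group of rank $r\geq 1$ acts smoothly, freely and homologically trivially on a product of at most $Cr\log(2r)+1$ spheres.*

By a recent preprint of VandeBogert [V, Corollary D], the group $(\mathbb Z/2)^r$ needs at least $r$ spheres. So the general bound is optimal up to a factor $O(\log 2r)$. We do not prove the exact conjecture.

Call a representation of a subgroup of $G$ *stable* if its character takes equal values on elements that are conjugate in $G$.

**Theorem C.** *Let $t\ge1$. Suppose that for each prime $p$ dividing $|G|$, a Sylow $p$-subgroup $S$ satisfies at least one of the following.*

1. *$S$ has a faithful stable representation $V$ such that $\dim V^H$ takes at most $t$ distinct values as $H$ runs over the nontrivial subgroups of $S$.*
2. *The elements of order $p$ in $S$ commute, and $\operatorname{rk}(S)\le t$.*
3. *$|S|\le p^t$.*

*Then $h(G)\le t$.*

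Condition 1 recovers (1), since for a representation of fixity $f$ the dimensions lie in $\{0,\dots,f\}$. Condition 2 gives the conjectured bound $h(G)\le\operatorname{rk}(G)$ for all nontrivial groups with abelian Sylow subgroups.

Conditions 2 and 3 give $h(\mathrm{Qd}(p))\le3$ for every odd $p$, because the Sylow subgroups at the other primes are cyclic or generalized quaternion. For this group, (1) gives at least $p$ spheres. Indeed, a faithful representation contains every nontrivial character of $(\mathbb Z/p)^2$, so it has fixity at least $p-1$.

Section 2 reduces the problem to a question about class functions at a single prime, and Sections 3–7 treat that question. Sections 5–7 use the classification of finite simple groups. Theorem C and the solvable case of Theorem A do not depend on it.

## 2. Chains of families and their realization

Call a complex function $\chi$ on a finite group $H$ *positive* if some positive integer multiple of it is the character of a nonzero representation. Write
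$$\langle\chi\rangle_H=\frac1{|H|}\sum_{x\in H}\chi(x).$$
For positive $\chi$, this mean is zero exactly when the representation has no nonzero fixed vector.

Suppose that $B\trianglelefteq H$ and that $\chi$ is a positive function on $B$, invariant under conjugation by $H$. Its extension by zero to $H$ equals
$$|H:B|^{-1}\operatorname{Ind}_B^H\chi. \tag{2}$$
So the extension is positive, and it has mean zero exactly when $\chi$ does.

A *$p$-family* in $G$ is a nonempty set of $p$-subgroups closed under conjugation and under taking subgroups.

**Definition.** A *step* $\mathcal F\to\mathcal F'$ consists of $p$-families $\mathcal F\supseteq\mathcal F'$ and a class function $\chi$ on $G$ such that

- $\chi|_H$ is positive for every $H\in\mathcal F$;
- $\langle\chi\rangle_H=0$ for every $H\in\mathcal F\setminus\mathcal F'$.

A *chain of length $t$* is a sequence of steps $\mathcal F_0\to\dots\to\mathcal F_t$. Let $c_p(G)$ be the least length of a chain from the family of all $p$-subgroups to $\{1\}$.

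Such chains exist by Lemma 3.2 below. The constant function $1$ gives a step $\mathcal F\to\mathcal F$, so a chain can always be lengthened.

**Theorem 2.1.** *If $G\ne1$, then $h(G)\le\max_p c_p(G)$.*

The proof uses three known results.

**(T1)** There is a contractible finite-dimensional $G$-CW complex whose isotropy groups all have prime power order. This is due to Leary and Nucinkis [LN]; see also [HY1, Theorem 2.1].

**(T2)** Let $B$ be a finite-dimensional $G$-CW complex. Suppose given complex representations $V_H$ of its isotropy groups, compatible up to isomorphism with inclusions and conjugations. Then for some $a\ge1$ there is a $G$-fibration $E\to B$ whose fibre over each point $x$ is $G_x$-homotopy equivalent to the unit sphere $S(V_{G_x}^{\oplus a})$. See [UY, Proposition 4.3] and [K, Proposition 2.7].

The total space of any such fibration is $G$-homotopy equivalent to a finite-dimensional $G$-CW complex. This follows from the proof of [UY, Proposition 4.4], which is stated for finite complexes. That proof builds the total space one skeleton at a time, attaching $(G\times_H S(V_H^{\oplus a}))\times D^j$ for each cell $G/H\times D^j$, and it works for any number of cells.

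**(T3)** Let $Z$ be a simply connected, finite-dimensional, free $G$-CW complex with finitely generated homology. Then $C_*(Z)$ is chain equivalent to a bounded complex of finitely generated projective $\mathbb ZG$-modules. If the Euler characteristic $\sigma(Z)\in\widetilde K_0(\mathbb ZG)$ of that complex vanishes, then $Z$ is $G$-homotopy equivalent to a finite free complex [W]. The group $\widetilde K_0(\mathbb ZG)$ is finite [S1].

The construction is the fibration method of [AS, K, UY], started from the complex in (T1) instead of from a point. This makes the primes independent of one another. Finiteness is restored at the end by taking joins, an idea that goes back to [S2].

*Proof of Theorem 2.1.* Put $t=\max_pc_p(G)\ge1$. For each prime $p$ dividing $|G|$, choose a chain $\mathcal F_{p,0}\to\dots\to\mathcal F_{p,t}$ from all $p$-subgroups to $\{1\}$. Let $\chi_{p,i}$ be the function in its $i$-th step, scaled so that $\chi_{p,i}(1)=1$. Put $\mathcal H_i=\bigcup_p\mathcal F_{p,i}$.

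We construct finite-dimensional $G$-CW complexes $X_0,\dots,X_t$ with these properties:

- the isotropy groups of $X_i$ lie in $\mathcal H_i$;
- $X_i$ is homotopy equivalent to a product of $i$ spheres of odd dimensions at least $3$;
- $G$ acts trivially on $H_*(X_i)$.

Take $X_0$ from (T1). Suppose that $B=X_{i-1}$ has been constructed and is homotopy equivalent to the product of spheres $P$.

Choose $m\ge1$ such that $m\chi_{p,i}|_H$ is a character for all $p$ and all $H\in\mathcal F_{p,i-1}$. These characters all have degree $m$. They define a compatible family of representations $V_H$ for $H\in\mathcal H_{i-1}$, because a nontrivial group is a $p$-group for at most one prime. Let $E\to B$ be given by (T2), with fibre $S^{2d-1}$. Let $E^{*k}$ be its $k$-fold fibrewise join.

If $H$ fixes a point of $E^{*k}$, then $H\in\mathcal H_{i-1}$ and $V_H^H\ne0$. Hence $H\in\mathcal H_i$.

Stable classes of spherical fibrations over the finite complex $P$ form a finite group under fibrewise join. A stably trivial spherical fibration is trivial once its fibre dimension exceeds $\dim P+1$. So there is an even $k_0$, with $2dk_0-1>\dim P+1$, such that
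$$E^{*k}\simeq P\times S^{2dk-1}\qquad\text{whenever } k_0\mid k.$$

The group $G$ acts on the Thom class of $E$ by a sign. Since $k$ is even, it fixes the Thom class $u$ of $E^{*k}$. The Gysin sequence identifies $H^j(E^{*k})$ equivariantly with $H^j(B)$ for $j<2dk-1$, and with $H^{j-2dk+1}(B)\cdot u$ for $j\ge 2dk-1$. The action on $E^{*k}$ is therefore homologically trivial. Take $X_i$ to be a finite-dimensional $G$-CW model of $E^{*k_0}$.

It remains to make $X_t$ finite. In the last step, rename $E^{*k_0}$ as $E$. Then every $E^{*k}$ has a finite-dimensional free model with all the properties required of $X_t$.

The space $E^{*(k+1)}$ is the double mapping cylinder of
$$E\longleftarrow E\times_BE^{*k}\longrightarrow E^{*k}.$$
By excision, $C_*(E^{*(k+1)},E^{*k})$ is equivalent to the chain complex of the Thom pair of the spherical fibration $E\times_BE^{*k}\to E$. This fibration has a $G$-invariant orientation and odd-dimensional fibre. Its Borel construction therefore has a Thom class of even degree.

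Lift the cap product with a Thom cocycle to the $G$-covers. This identifies $C_*(E^{*(k+1)},E^{*k})$ with an even shift of $C_*(E)$ in the derived category of $\mathbb ZG$. Consequently
$$\sigma(E^{*(k+1)})=\sigma(E^{*k})+\sigma(E),$$
and so $\sigma(E^{*k})=k\,\sigma(E)$. Take $k=|\widetilde K_0(\mathbb ZG)|$ and apply (T3). ∎

## 3. Elementary chains

Fix a prime $p$. For $N\trianglelefteq G$, let $\mathcal F(N)$ be the family of $p$-subgroups $H$ with $H\cap N=1$. For normal subgroups $N\le M$ of $G$, let $c_p(N,M)$ be the least length of a chain in $G$ from $\mathcal F(N)$ to $\mathcal F(M)$. Then $c_p(G)=c_p(1,G)$, and
$$c_p(N,M')\le c_p(N,M)+c_p(M,M')\qquad(N\le M\le M').$$

For a finite group $X$, define $c_p^{\rm Aut}(X)$ in the same way as $c_p(X)$, but require all families and functions to be invariant under $\operatorname{Aut}(X)$.

**Lemma 3.1.** $c_p(N,M)\le c_p^{\rm Aut}(M/N)$.

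*Proof.* Let $\mathcal E_0\to\dots\to\mathcal E_t$ be an invariant chain in $M/N$ from all $p$-subgroups to $\{1\}$, with functions $\chi_i$. For $H\in\mathcal F(N)$, the group $H\cap M$ maps isomorphically onto a subgroup $\bar H$ of $M/N$. Put
$$\mathcal F_i=\{H\in\mathcal F(N):\bar H\in\mathcal E_i\}.$$
Then $\mathcal F_0=\mathcal F(N)$ and $\mathcal F_t=\mathcal F(M)$.

Inflate $\chi_i$ to $M$ and extend it by zero. The result is a class function on $G$. By (2), applied to $H\cap M\trianglelefteq H$, it defines a step $\mathcal F_{i-1}\to\mathcal F_i$. ∎

The functions in the next lemma generalize one used by Klaus [K, §4] for abelian isotropy groups.

**Lemma 3.2.** *Let $\mathcal F$ be a $p$-family and let $D\subseteq G$ be invariant under conjugation. Suppose that $H\cap D$ is a subgroup of order at most $p^t$ for each $H\in\mathcal F$. Then there is a chain of length $t$ from $\mathcal F$ to $\{H\in\mathcal F:H\cap D=1\}$. The chain is invariant under $\operatorname{Aut}(G)$ if $\mathcal F$ and $D$ are.*

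*Proof.* Let $\mathcal G_j=\{H\in\mathcal F:|H\cap D|\le p^j\}$. For $j\ge1$, put $\chi_j=p^j1_{\{1\}}-1_D$, where $1_D$ is the indicator function of $D$.

Let $H\in\mathcal G_j$. The subgroup $B=H\cap D$ is normal in $H$, and
$$\chi_j|_B=\frac{p^j}{|B|}\,\mathrm{reg}_B-1.$$
This is a nonzero character, and its mean is zero when $|B|=p^j$. By (2), $\chi_j$ defines a step $\mathcal G_j\to\mathcal G_{j-1}$. ∎

**Corollary 3.3.** *Let $N\le M$ be normal subgroups of $G$.*

(a) *For every finite group $X$, $c_p^{\rm Aut}(X)\le\log_p|X|_p$. Hence $c_p(N,M)\le\log_p|M:N|_p$.*

(b) *If the elements of order $p$ commute in each $p$-subgroup of $M/N$, then $c_p(N,M)\le\operatorname{rk}_p(G)$.*

(c) *If $M/N$ is solvable of derived length $d$, then $c_p(N,M)\le d\operatorname{rk}_p(G)$.*

*Proof.* For (a), apply Lemma 3.2 to $X$ with $D=X$, and then Lemma 3.1.

For (b), take $\mathcal F=\mathcal F(N)$ and $D=\{x\in M:x^p=1\}$. If $H\in\mathcal F(N)$, then $H\cap M$ embeds in $M/N$. So $H\cap D$ is an elementary abelian subgroup of $G$, and it is trivial exactly when $H\cap M$ is trivial.

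For (c), apply (b) along the derived series. ∎

Note that (b) and (c) involve the rank of $G$, even when the section $M/N$ has much larger rank.

*Proof of Theorem C.* We may assume $G\neq1$. By Theorem 2.1, it suffices to show that $c_p(G)\le t$ for each $p$. Under conditions 2 and 3, this follows from Corollary 3.3.

Under condition 1, extend the character of $V$ to a class function $\psi$ on $G$. Let $d_1<\dots<d_s$, with $s\le t$, be the values of $\dim V^H$ for $1\ne H\le S$. Since $V$ is faithful, $d_s<\dim V$.

Let $\mathcal F_0$ consist of all $p$-subgroups, and put $\mathcal F_i=\{H\in\mathcal F_0:\langle\psi\rangle_H>d_i\}$. Every $H\in\mathcal F_{i-1}$ has $\langle\psi\rangle_H\ge d_i$. Hence $\psi-d_i$ defines a step $\mathcal F_{i-1}\to\mathcal F_i$. Finally, $\mathcal F_s=\{1\}$. ∎

Subtracting trivial summands in this way is the character form of the Stiefel manifold construction in [UY].

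## 4. Solvable normal subgroups

**Lemma 4.1.** *Let $P$ be a $p$-group of rank at most $r$, where $r\ge1$. Put $d=\lceil\log r\rceil$ for odd $p$, and $d=\lceil\log r\rceil+1$ for $p=2$. Then the elements of order $p$ in the $d$-th derived subgroup $P^{(d)}$ commute.*

*Proof.* Put $e=p$ for odd $p$, and $e=4$ for $p=2$. Let $B$ be maximal among the normal abelian subgroups of $P$ of exponent dividing $e$. By Alperin's theorem [A], every element of $C_P(B)$ of order dividing $e$ lies in $B$.

The group $P$ acts by unitriangular matrices on $B/B^p$, which has dimension at most $r$. Its image therefore has derived length at most $\lceil\log r\rceil$.

For $p=2$, write $B$ additively. The automorphisms acting trivially on $B/2B$ have the form $1+\phi$ with $\phi:B\to2B$. The composite of two such maps $\phi$ is zero, so these automorphisms commute.

In both cases $P^{(d)}\le C_P(B)$, and the lemma follows. ∎

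Corollary 3.3 now gives $c_p(P)\le(d+1)r$. With Theorem 2.1, this proves the assertion about $p$-groups in Theorem A.

### Groups acting on a p-group of small rank

Let $K$ be a $p$-group of rank at most $r$. By Thompson's critical subgroup theorem [G, Theorem 5.3.11], $K$ has a characteristic subgroup $K_0$ such that $K_0/Z(K_0)$ is elementary abelian and every nontrivial $p'$-automorphism of $K$ acts nontrivially on $K_0$. Put
$$A(K)=\{z\in Z(K_0):z^p=1\},\qquad V(K)=K_0/Z(K_0).$$
Commutation gives an alternating bilinear map $b:V(K)\times V(K)\to A(K)$, equivariant for $\operatorname{Aut}(K)$. Call a subspace *isotropic* if $b$ vanishes identically on it. We have the following two facts.

**(K1)** The space $A(K)$ and all isotropic subspaces of $V(K)$ have dimension at most $r$. Indeed, an isotropic subspace has abelian preimage in $K_0$.

**(K2)** A $p'$-automorphism of $K$ that acts trivially on $A(K)$ and $V(K)$ is trivial. Indeed, by coprime action it is trivial on $Z(K_0)$ and then on $K_0$ [G, Theorems 5.2.4 and 5.3.2].

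The dimension of $V(K)$ can be much larger than $r$. The next lemma bounds its composition factors, counted without multiplicity.

For a finite group $Y$ and a simple $\mathbb F_pY$-module $U$, let $d(U)$ be the dimension of $U$ over the field $\operatorname{End}_Y(U)$. Put
$$\delta(U)=\begin{cases}\dim_{\mathbb F_p}U&\text{if }d(U)\ge2,\\ 1&\text{if }d(U)=1.\end{cases}$$
In both cases $d(U)\le\delta(U)$.

**Lemma 4.2.** *Let $V$ and $A$ be finite $\mathbb F_pY$-modules, with trivial action on $A$. Let $b:V\times V\to A$ be an invariant alternating bilinear map whose isotropic subspaces have dimension at most $r$. Then there are simple modules $U_1,\dots,U_s$ with*
$$\sum_j\delta(U_j)\le3r$$
*such that every composition factor of $V$ is isomorphic to some $U_j$ or $U_j^*$.*

*Proof.* We first show that a simple module $U$ with such a map $b$ has an isotropic subspace of dimension at least $\delta(U)/3$. This is clear if $b=0$. It is also clear if $d(U)=1$, since every $\mathbb F_p$-line is isotropic.

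Otherwise, put $F=\operatorname{End}_Y(U)$. Compose $b$ with a linear form on $A$ to obtain a nonzero invariant alternating form $\beta$. It is nondegenerate because $U$ is simple. By Schur's lemma, every invariant $\mathbb F_p$-valued bilinear form on $U$ is $\beta(ax,y)$ for some $a\in F$.

Taking adjoints with respect to $\beta$ defines an automorphism $\tau$ of $F$ with $\tau^2=1$. Define $B:U\times U\to F$ by
$$\operatorname{Tr}_{F/\mathbb F_p}\bigl(aB(x,y)\bigr)=\beta(ax,y)\qquad(a\in F).$$
Then $B$ is nondegenerate and $\tau$-sesquilinear, and $B(y,x)=-B(x,y)^\tau$.

If $\tau\ne1$, a nonzero scalar multiple of $B$ is hermitian. If $\tau=1$, then $\operatorname{Tr}(a^2B(x,x))=\beta(ax,ax)=0$ for all $a$. Since the squares span $F$ additively, $B$ is alternating.

In either case $B$ vanishes on an $F$-subspace of dimension $\lfloor d(U)/2\rfloor\ge d(U)/3$. All the forms $\beta(ax,y)$ vanish on that subspace, so it is isotropic for $b$. This proves the claim.

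Now let $V_0$ be a maximal isotropic submodule of $V$. The quotient $V/V_0^\perp$ embeds in $\operatorname{Hom}(V_0,A)$. Its composition factors are therefore duals of composition factors of $V_0$.

The module $V'=V_0^\perp/V_0$ inherits $b$ and has no nonzero isotropic submodule. Let $V''$ be its socle. The submodule $V''\cap V''^\perp$ is isotropic, hence zero. So $V''^\perp=0$, and $V'$ embeds in $\operatorname{Hom}(V'',A)$. The composition factors of $V'$ are therefore duals of simple submodules of $V'$.

Choose simple submodules $W_1,\dots,W_k$ of $V'$, one from each class under isomorphism and duality. Their sum is direct. They are pairwise orthogonal, because $W_i\not\cong W_j^*$ for $i\ne j$. Choose an isotropic subspace in each $W_i$ as in the claim, and take the preimage of their sum in $V_0^\perp$. This preimage is isotropic, so
$$\dim V_0+\tfrac13\sum_i\delta(W_i)\le r.$$
The composition factors of $V_0$, together with the $W_i$, form the required list. ∎

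**Proposition 4.3.** *If $R$ is a solvable normal subgroup of $G$ and $r=\operatorname{rk}(G)\geq 1$, then $c_p(1,R)=O(r\log2r)$.*

*Proof.* Put $N=O_{p'}(R)$, $\bar R=R/N$ and $K=O_p(\bar R)$. Then $\operatorname{rk}_p(\bar R)\le r$. By the Hall–Higman lemma, $C_{\bar R}(K)\le K$ [G, Theorem 6.3.2].

Let $Y=C_{\bar R}(A(K))$. By (K1), $\bar R/Y$ embeds in $GL_r(\mathbb F_p)$. Apply Lemma 4.2 to the $Y$-module $V(K)$, and let $Q$ be the kernel of the action of $Y$ on $\bigoplus_jU_j$. Since $\sum_jd(U_j)\le3r$, the group $Y/Q$ embeds in $GL_{3r}(\overline{\mathbb F}_p)$.

A $p'$-element of $Q$ acts trivially on $A(K)$. It also acts trivially on all composition factors of $V(K)$, and hence on $V(K)$. By (K2) it centralizes $K$, so it is trivial. Thus $Q$ is a $p$-group.

A solvable linear group of degree $n$, over any field, has derived length $O(\log2n)$ [N]. Apply this to $\bar R/Y$ and $Y/Q$, and apply Lemma 4.1 to $Q$. We obtain $e=O(\log2r)$ such that $\bar R^{(e)}$ is a $p$-group whose elements of order $p$ commute.

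The preimage $M$ of $\bar R^{(e)}$ in $R$ is normal in $G$. Corollary 3.3 gives
$$c_p(1,N)=0,\qquad c_p(N,M)\le r,\qquad c_p(M,R)\le er.\qquad∎$$

## 5. Sections that are products of simple groups

Rank can increase on passing to a quotient. We show that the rank of $G$ nevertheless gives linear control of the sections of $G$ that are products of nonabelian simple groups.

For a nonabelian simple group $L$, let $\mu_p(L)$ be the least dimension of a nontrivial simple $\mathbb F_pL$-module.

**Proposition 5.1.** *Suppose that a product $L_1\times\dots\times L_k$ of nonabelian simple groups is a section of $G$. Then for every prime $p$,*
$$\sum_i\min\{\operatorname{rk}_p(L_i),\mu_p(L_i)\}\le7\operatorname{rk}_p(G).$$

*Proof.* We begin with an estimate for modules. Let $U$ be a simple $\mathbb F_p$-module for a product of some of the $L_i$, and let $I$ index the factors that act nontrivially. We claim that
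$$\sum_{i\in I}\mu_p(L_i)\le\dim_{\mathbb F_p}U. \tag{3}$$
Let $F$ be the endomorphism field of $U$. Then $U\otimes_F\bar F$ is a tensor product of simple $\bar FL_i$-modules $W_i$, for $i\in I$, each of dimension at least $2$. The isomorphism class of each $W_i$ is Galois invariant over the finite field $F$, so $W_i$ is realizable over $F$. Hence $\mu_p(L_i)\le[F:\mathbb F_p]\dim W_i$. A product of integers at least $2$ is at least their sum, which proves (3).

Put $r=\operatorname{rk}_p(G)$. Choose a subgroup $X\le G$ of least order that has a surjection $\pi:X\to\prod_iL_i$. By minimality, the kernel lies in the Frattini subgroup of $X$, so it is nilpotent. Factoring out its $p'$-part does not change the Sylow $p$-subgroups. We may therefore assume that $K=\ker\pi$ is a $p$-group and that $\operatorname{rk}_p(X)\le r$.

Put $A=A(K)$ and $V=V(K)$. Recall that a normal $p$-subgroup acts trivially on every simple module in characteristic $p$. We divide the indices into three sets.

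*First set.* Let $I_1$ consist of the $i$ for which $L_i$ acts nontrivially on some $X$-composition factor of $A$. By (3) and (K1),
$$\sum_{i\in I_1}\mu_p(L_i)\le r.$$

*Second set.* Let $Y$ be generated by the $p'$-elements of $\pi^{-1}(\prod_{i\notin I_1}L_i)$. These elements act trivially on the composition factors of $A$, hence on $A$. So Lemma 4.2 applies to the $Y$-module $V$.

The group $Y$ maps onto the perfect group $\prod_{i\notin I_1}L_i$, with kernel a $p$-group. Its nontrivial simple modules $U$ therefore have $d(U)\ge2$ and $\delta(U)=\dim U$. Let $I_2$ consist of the $i\notin I_1$ for which $L_i$ acts nontrivially on some $Y$-composition factor of $V$. By (3) and Lemma 4.2,
$$\sum_{i\in I_2}\mu_p(L_i)\le3r.$$

*Third set.* Let $I_3$ consist of the remaining indices. For $i\in I_3$, let $Y_i$ be generated by the $p'$-elements of $\pi^{-1}(L_i)$. These elements act trivially on $A$ and $V$. By (K2), $Y_i$ centralizes $K$.

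The abelianization of $Y_i$ is a $p$-group generated by $p'$-elements, so it is trivial. Thus $Y_i$ is a perfect central extension of $L_i$. For distinct $i,j\in I_3$ we have $[Y_i,Y_j]\le K$, and the three subgroups lemma gives $[Y_i,Y_j]=1$.

The Schur multiplier of a finite simple group is generated by at most two elements [GLS, §6.1]. Let $E_i\le L_i$ be an elementary abelian $p$-subgroup of rank $\operatorname{rk}_p(L_i)$. Commutation in $Y_i$ gives an alternating map on $E_i$ with values in an $\mathbb F_p$-space of dimension at most $2$.

A maximal isotropic subspace $B_i\le E_i$ equals its orthogonal complement, which has codimension at most $2\dim B_i$. Thus $\dim B_i\ge\operatorname{rk}_p(L_i)/3$. The preimages of the $B_i$ in the $Y_i$ generate an abelian $p$-group that maps onto $\prod_{i\in I_3}B_i$. Therefore
$$\sum_{i\in I_3}\operatorname{rk}_p(L_i)\le3r.$$

Adding the three inequalities proves the proposition. ∎

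For each isomorphism type of nonabelian simple group $L$, fix one of the following descriptions, with parameters $n=n(L)$ and $f=f(L)$.

- $L$ is the alternating group $A_n$. Put $f=1$.
- $L$ is sporadic or the Tits group. Put $n=f=1$.
- $L$ is a group of Lie type ${}^dX_n(q)$, with $q=\ell^f$ and $\ell$ prime. Here $n$ is the rank of the ambient adjoint algebraic group. Our conventions are ${}^2A_n(q)=PSU_{n+1}(q)$, and $f$ odd for the Suzuki and Ree groups.

We use the following standard facts [GLS, Chapters 2 and 5].

**(S1)** $|\operatorname{Out}(L)|\le6(n+1)f$.

**(S2)** If $L$ is of Lie type, then $|L|_\ell\le q^{2n^2}$. Moreover, $L$ contains an elementary abelian subgroup of order $q$ and an element of order at least $(q-1)/2$.

**(S3)** If $L$ is of Lie type and $n\ge10$, then $L$ is classical, and a Levi subgroup of $L$ contains a central quotient of $SL_{\lfloor n/2\rfloor}(q)$.

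**Corollary 5.2.** *Let $L_1\times\dots\times L_k$ be as in Proposition 5.1, and let $r=\operatorname{rk}(G)$.*

(a) $\sum_in(L_i)=O(r)$.

(b) *For each prime $\ell$, the sum of $n(L_i)^2f(L_i)$ over the factors of Lie type in characteristic $\ell$ is $O(r)$.*

*Proof.* Before applying Proposition 5.1, we may discard factors, and we may replace any factor $L$ by a nonabelian simple section $L^*$ of it.

(a) Use $p=2$. If $n<10$, take $L^*=L$. Its contribution to the sum in Proposition 5.1 is at least $1$.

If $n\ge10$, take $L^*=A_m$ with $m=\lfloor n/2\rfloor$, using (S3) for groups of Lie type. We have $\operatorname{rk}_2(A_m)\ge2\lfloor m/4\rfloor$. Diagonalizing an elementary abelian $3$-subgroup over $\mathbb F_4$ shows that $\mu_2(A_m)\ge\lfloor m/3\rfloor$. So each factor contributes at least an absolute constant times $n$.

(b) Use $p=\ell$. If $n<24$, take $L^*=L$. By (S2), $\operatorname{rk}_\ell(L)\ge f$. Elements of $GL_\mu(\mathbb F_\ell)$ have order less than $\ell^\mu$, so (S2) also gives $\mu_\ell(L)\ge f$.

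If $n\ge24$, put $m=6\lfloor n/24\rfloor$ and take $L^*=PSL_m(q^2)$. This is a section of $L$ by (S3), since $SL_m(q^2)\le SL_{2m}(q)$. Put $g=2f$. The block unipotent matrices with two diagonal blocks of size $m/2$ show that $\operatorname{rk}_\ell(L^*)\ge gm^2/4$. It now suffices to prove
$$\mu_\ell(L^*)\ge g\binom m2. \tag{4}$$
The reason for our choice of $m$ is that $\gcd(m,q^2-1)>1$. Thus $SL_m(q^2)$ has nontrivial centre, and its natural module is not a module for $L^*$.

Let $U$ be a nontrivial simple $\mathbb F_\ell L^*$-module. Over $\overline{\mathbb F}_\ell$ it is the sum of the $e$ distinct Frobenius twists of a simple module $W$. By Steinberg's theorems [St],
$$W\cong\bigotimes_{i\in\mathbb Z/g}L(\lambda_i)^{[i]}$$
for uniquely determined $\ell$-restricted weights $\lambda_i$. Here $L(\lambda)$ is the simple module of highest weight $\lambda$, and $[i]$ denotes the $i$-th Frobenius twist.

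Twisting shifts the sequence $(\lambda_i)$ cyclically, so this sequence has period $e$. Hence at least $x=g/e$ of its terms are nonzero. Every nontrivial $L(\lambda)$ has dimension at least $m$. If at least two terms are nonzero, then
$$\dim U\ge\frac gx\,m^{\max(x,2)}\ge\frac{gm^2}2.$$

Otherwise $e=g$, and $W$ is a twist of a single $L(\lambda)$. The Weyl orbit of $\lambda$ has at least $\binom m2$ elements unless $\lambda=a\omega_1$ or $\lambda=a\omega_{m-1}$ with $0<a<\ell$. In these cases $L(\lambda)$ is the $a$-th symmetric power of the natural module or of its dual. The centre rules out $a=1$, and for $a\ge2$ the dimension is at least $\binom{m+1}2$. This proves (4). ∎

## 6. Groups of Lie type away from their characteristic

For a group of Lie type in characteristic $\ell\ne p$, the order of a Sylow $p$-subgroup is not bounded in terms of the rank. So Corollary 3.3(a) is not enough. We construct many class functions that vanish on the part of a Sylow subgroup outside a maximal torus, and then choose among them at random.

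**Proposition 6.1.** *Let $L$ be simple of Lie type in characteristic $\ell\ne p$, with parameters $n$ and $f$. For every $k\ge1$,*
$$c_p^{\rm Aut}(L^k)=O\bigl(nk\log(2nkf)\bigr).$$

*Proof.* Put $X=L^k$ and $s=nk$. Then $X$ lies in a connected semisimple algebraic group $\mathbf G$ of rank $s$ over $\overline{\mathbb F}_\ell$, namely the $k$-th power of the adjoint group containing $L$.

Let $S$ be a Sylow $p$-subgroup of $X$. Since $p\ne\ell$, it normalizes a maximal torus $\mathbf T$ of $\mathbf G$, by the Borel–Serre theorem [SS, II.5.16]. Put $T=S\cap\mathbf T$.

Let $\Lambda\cong\mathbb Z^s$ be the character lattice of $\mathbf T$, let $\Phi$ be the root system, and let $W$ be the Weyl group. An element of $W$ is determined by the images of the simple roots, so
$$|\Phi|\le4s^2,\qquad |S:T|\le|W|\le(4s^2)^s.$$
Fix an embedding $\overline{\mathbb F}_\ell^{\times}\to\mathbb C^\times$, and use it to regard elements of $\Lambda$ as complex characters of $\mathbf T$. Every linear character of a finite subgroup of $\mathbf T$ is the restriction of an element of $\Lambda$.

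**Step 1: positive class functions.** Let $m$ be the largest order of a $p$-element of $W$. Since $W$ acts faithfully on $\Lambda$, we have $\varphi(m)\le s$, and so $m\le2s$. For $t\in\mathbf T$ and $\lambda\in\Lambda$, define
$$\Delta(t)=\prod_{\alpha\in\Phi}\bigl(1+\alpha(t)+\dots+\alpha(t)^{m-1}\bigr),\qquad
\theta_\lambda(t)=\Delta(t)\sum_{w\in W}(w\lambda)(t).$$
Both are $W$-invariant nonempty sums of linear characters.

Let $\Sigma\subset\Lambda$ be the set of characters occurring in $\Delta$. In the basis of simple roots, the coordinates of a root have absolute value at most $6$. Those of an element of $\Sigma$ therefore have absolute value at most $6m|\Phi|\le48s^3$. Hence
$$|\Sigma|\le(97s^3)^s.$$

Semisimple conjugacy classes of $\mathbf G$ correspond to $W$-orbits in $\mathbf T$. So $\theta_\lambda$ extends to a class function on $\mathbf G$, which we take to be zero on non-semisimple elements.

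We claim that $\theta_\lambda$ vanishes on $S\setminus T$. An element $x\in S\setminus T$ maps to a nontrivial $p$-element $w\in W$. The action of $\operatorname{Ad}(x)$ on $\operatorname{Lie}\mathbf T$ is the reduction modulo $\ell$ of the action of $w$ on the cocharacter lattice. Reduction in characteristic $\ell$ is injective on roots of unity of $p$-power order. Thus $\operatorname{Ad}(x)$ has an eigenvalue $\zeta\ne1$ with $\zeta^m=1$.

The element $x$ is semisimple, so it is conjugate to some $t\in\mathbf T$. The eigenvalues of $\operatorname{Ad}(t)$ on $\operatorname{Lie}\mathbf G$ are $1$ and the values $\alpha(t)$. Therefore $\alpha(t)=\zeta$ for some root $\alpha$, and $\Delta(t)=0$. This proves the claim.

By (2), $\theta_\lambda$ is positive on every $H\le S$. Moreover,
$$\langle\theta_\lambda\rangle_H\ne0\ \Longrightarrow\ w\lambda+\nu\text{ is trivial on }H\cap T\text{ for some }w\in W,\ \nu\in\Sigma. \tag{5}$$

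Choose a set $\Gamma\subset\operatorname{Aut}(X)$ of representatives for $\operatorname{Out}(X)$. By Sylow's theorem, we may assume that each of them preserves $S$. The function
$$\chi_\lambda=\sum_{\gamma\in\Gamma}\theta_\lambda\circ\gamma$$
on $X$ is invariant under $\operatorname{Aut}(X)$ and positive on every $p$-subgroup.

**Step 2: a random choice.** Choose $\lambda$ uniformly from a set of representatives for $\Lambda/|T|\Lambda$. For each $w\in W$ and each $B\le T$, the restriction $(w\lambda)|_B$ is uniformly distributed among the $|B|$ linear characters of $B$.

For $H\le S$ and $\gamma\in\Gamma$, we have $|\gamma(H)\cap T|\ge|H|/|W|$. By (5) and the union bound,
$$\Pr\bigl[\langle\chi_\lambda\rangle_H\ne0\bigr]\le\frac J{|H|},\qquad\text{where } J=|\Gamma|\,|W|^2\,|\Sigma|.$$

Let $a$ be the least integer with $p^a>J^2$. The abelian group $T$ has rank at most $s$, so each quotient of $T$ has at most $p^s$ subgroups of order $p$. Hence $T$ has at most $p^{as}$ subgroups of order $p^a$.

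Choose $\lambda_1,\dots,\lambda_{2s}$ independently. Consider the subgroups of $T$ of order $p^a$ on which every $\chi_{\lambda_j}$ has nonzero mean. Their expected number is at most
$$p^{as}\left(\frac J{p^a}\right)^{2s}=\left(\frac{J^2}{p^a}\right)^s<1.$$
Fix a choice for which there is no such subgroup.

**Step 3: the chain.** Let $\mathcal E_i$ consist of the $p$-subgroups $H\le X$ with $\langle\chi_{\lambda_j}\rangle_H\ne0$ for all $j\le i$. A vector fixed by a group is fixed by its subgroups, so these are $p$-families. They form an $\operatorname{Aut}(X)$-invariant chain
$$\mathcal E_0\to\dots\to\mathcal E_{2s},$$
which starts with all $p$-subgroups.

Suppose $H\le S$ lies in $\mathcal E_{2s}$. Then $H\cap T$ has no subgroup of order $p^a$, so $|H\cap T|\le J^2$ and $|H|\le J^3$. By Sylow's theorem, all members of $\mathcal E_{2s}$ have order at most $J^3$. Lemma 3.2, with $D=X$, completes the chain and gives
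$$c_p^{\rm Aut}(X)\le2s+3\log J.$$

By (S1), $|\Gamma|\le k!\,(6(n+1)f)^k$. Together with the bounds on $|W|$ and $|\Sigma|$, this gives $\log J=O(s\log(2sf))$. ∎

## 7. Proof of Theorem A

Let $r=\operatorname{rk}(G)\ge1$, and fix a prime $p$. By Theorem 2.1, the general bound follows once we show that $c_p(G)=O(r\log2r)$.

Let $R$ be the largest solvable normal subgroup of $G$, and let $M/R$ be the socle of $G/R$. Write
$$M/R=\prod_jL_j^{k_j},$$
where the $L_j$ are pairwise nonisomorphic nonabelian simple groups, with parameters $n_j$ and $f_j$. Each $L_j^{k_j}$ is normal in $G/R$. The centralizer of $M/R$ in $G/R$ is trivial, so $G/M$ embeds in $\operatorname{Out}(M/R)$. Corollary 5.2 gives
$$\sum_jk_jn_j=O(r),\qquad f_j=O(r)\ \text{ for every } j. \tag{6}$$

**The subgroup $R$.** Proposition 4.3 gives $c_p(1,R)=O(r\log2r)$.

**The section $M/R$.** Repeated use of Lemma 3.1 gives
$$c_p(R,M)\le\sum_jc_p^{\rm Aut}(L_j^{k_j}).$$
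There are three kinds of terms.

- If $L_j$ is alternating, sporadic or the Tits group, then $\log_p|L_j|_p=O(n_j)$. By Corollary 3.3(a) and (6), these terms total $O(r)$.
- If $L_j$ is of Lie type in characteristic $p$, then $\log_p|L_j|_p\le2n_j^2f_j$ by (S2). By Corollaries 3.3(a) and 5.2(b), these terms total $O(r)$.
- If $L_j$ is of Lie type in another characteristic, then Proposition 6.1 and (6) bound its term by $O(k_jn_j\log2r)$. These terms total $O(r\log2r)$.

**The quotient $G/M$.** By Corollary 3.3(a), (S1) and (6),
$$c_p(M,G)\le\log|\operatorname{Out}(M/R)|\le\sum_jk_j\log\bigl(6k_j(n_j+1)f_j\bigr)=O(r\log2r).$$

Adding the three estimates gives $c_p(G)=O(r\log2r)$, uniformly in $p$. This proves the general bound.

If $G$ is nonabelian simple, then $R=1$ and $M=G$, and there is a single term, with $k=1$. A term of either of the first two kinds is $O(r)$. A term of the third kind is $O(n\log(2nf))=O(n^2f)$, which is $O(r)$ by Corollary 5.2(b). Hence $h(G)=O(r)$.

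The bounds for $p$-groups were proved after Lemma 4.1. ∎
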